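\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\hh{\hat h}
\def\Sp{\operatorname{Sp}}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\TT{\mathbb T}

\begin{document}

\title[A Lehmer inequality for abelian varieties]
{Theta determinants and a Lehmer inequality for abelian varieties with large monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety of dimension $g\geq 2$ over the function field of a complex curve, with monodromy of finite index in the integral symplectic group. We prove that a non-torsion point of degree $D$ has canonical height at least $cD^{-8/(2g+1)}$. For $g\geq 4$ this establishes the Lehmer inequality $\hh\geq c/D$, with a power of $D$ to spare. In every dimension, the exponent is less than four times the conjectured optimum $1/g$.
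\end{abstract}

\maketitle

\section{Introduction}

Lower bounds for heights are among the basic tools of Diophantine geometry. Their prototype is Lehmer's question whether an algebraic number of degree $D$ and positive height has height at least $c/D$. For an abelian variety $A$ over a number field or a function field $K$, the corresponding inequality is
\begin{equation}\label{leh}
\hh(P)\geq c\,[K(P):K]^{-\kappa},\qquad P\in A(\bar K)\text{ non-torsion},
\end{equation}
with $\kappa=1$. Here $\hh$ is a canonical height and $c>0$ is independent of $P$. If $A$ is geometrically simple of dimension $g$ (and, over a function field, not isotrivial), one expects even $\kappa=1/g$, see \cite{DH}. The division points of a fixed point show that no smaller exponent is possible.

Over number fields, Masser \cite{Ma} proved \eqref{leh} with an exponent that grows with $g$. David and Hindry \cite{DH} obtained every $\kappa>1/g$ when $A$ has complex multiplication. Over function fields, Silverman \cite{Si}, refining a method of Hindry and Silverman \cite{HS}, obtained $\kappa=2$ for elliptic curves. Looper and Silverman \cite{LS} gave a bound with exponent $2$ for a part of the canonical height on certain abelian surfaces. Looper and Yap \cite{LY} recently proved a lower bound, valid in all dimensions, in terms of the gonality of the field of definition. We know of no published bound with $\kappa\leq 1$ for a non-isotrivial simple abelian variety of dimension at least two over a complex function field.

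In this article we consider abelian varieties with \emph{large monodromy}, see Definition~\ref{lm}. A standard example is the Jacobian of $y^2=(x-t)f(x)$ over $\CC(t)$. Our main result, Theorem~\ref{main}, states that \eqref{leh} then holds with
$$\kappa=\frac{8}{2g+1}.$$
This is less than $2$ for all $g\geq 2$ and less than $1$ for all $g\geq 4$. Nothing is assumed about the places of bad reduction or about special fibres. We do not reach the conjectured exponent $1/g$, but we obtain its order of magnitude.

The proof takes place in a single complex fibre of $A$, where the conjugates of $P$ form a finite subset of a real torus. If $\hh(P)$ is small, this set is almost invariant under monodromy. That principle is due to Cantat, Gao, Habegger and Xie \cite{CGHX}, who used it in qualitative form. An almost invariant set can be small only if it lies near torsion points of low order; for results of this kind on random walks, see \cite{BFLM}. The main task is to exclude this alternative, with bounds independent of the degree of $P$. We do so using a determinant of theta functions, which vanishes on the zero section and whose logarithm is almost subharmonic even near the degenerate fibres.

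In Section~\ref{secpre} we recall what is needed about heights and Hodge metrics. Section~\ref{secinv} treats the almost invariant measure attached to $P$. The theta determinant is introduced in Section~\ref{secdet}, where it leads to an equidistribution estimate, Proposition~\ref{equi}. In Section~\ref{secleh} we deduce the main theorem by counting conjugates along orbits of a Heisenberg group.

\section{Preliminaries}\label{secpre}

Let $K$ be the function field of a smooth projective complex curve $B$, and let $A/K$ be a polarized abelian variety of dimension $g\geq 2$. We put $n=2g$. The canonical height $\hh$ on $A(\bar K)$ is taken with respect to a symmetric ample line bundle; any two choices are comparable. Removing at least three points from $B$, we get a hyperbolic curve $U$ over which $A$ extends to an abelian scheme.

\begin{Definition}\label{lm}
We say that $A$ has large monodromy if the image $\Gamma$ of $\pi_1(U,b)$ has finite index in the group of automorphisms of $H_1(A_b,\ZZ)$ that preserve the polarization form.
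\end{Definition}

We assume this throughout. Finite extensions of $K$ and isogenies preserve the assumption, and change heights and degrees by bounded factors. Thus we may take the polarization to be principal, so that $\Gamma\subseteq\Sp_n(\ZZ)$.

\subsection{The Hodge norm}

Give $U$ its complete metric of curvature $-1$, with area element $dA$ and Laplacian $\Delta$. The cusps have disjoint neighbourhoods $\{\sigma+iy;\ \sigma\in\RR/\ZZ,\ y\geq1\}$, on which $dA=y^{-2}d\sigma\,dy$. We extend $y$ by $1$ to the rest of $U$.

Locally, $A_b=\CC^g/(\ZZ^g+\tau\ZZ^g)$, where $\tau$ is holomorphic in $b$. Write $Y=\operatorname{Im}\tau$ and $H(z,w)=z^tY^{-1}\bar w$. A vector $z=u+\tau v$ has \emph{Betti coordinates} $x=(u,v)\in\RR^n$ and \emph{Hodge norm} $\|x\|=\|z\|=H(z,z)^{1/2}$. We write $|x|$ for the Euclidean norm on $\RR^n$, and also for the distance to $0$ in $\TT=\RR^n/\ZZ^n$ or in $\RR/\ZZ$.

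By the Schwarz lemma for the Siegel half-space, $Y^{-1/2}\,d\tau\,Y^{-1/2}$ has operator norm at most $1$ on unit tangent vectors. It follows that
\begin{equation}\label{schw}
\Delta\log\det Y\geq-g,\qquad\big|\nabla\log\|x\|^2\big|\leq1\quad\text{for constant }x\neq0.
\end{equation}
Cut $U$ along geodesics between cusps to obtain an ideal polygon $\mathcal F$. Over $\mathcal F$, we identify all fibres with $\TT$ by Betti coordinates. Then \eqref{schw} gives
\begin{equation}\label{comp}
y^{-1/2}|x|\ll\|x\|\ll y^{1/2}|x|.
\end{equation}

Let $z$ be a non-vanishing local holomorphic section of the Lie algebra bundle, with Betti coordinates $x$, and let $f=\log\|z\|^2$. By \eqref{schw} and a direct computation,
\begin{equation}\label{grad}
|\nabla f|\leq1+\frac{2\|\nabla x\|}{\|x\|},\qquad\Delta(v^tYv)=\|\nabla x\|^2.
\end{equation}
We identify the Lie algebra with $H^{-1,0}\subset H_1(A_b,\CC)$. The flat derivative of $z$ is then $D'z+\vartheta z$, where $D'z\in H^{-1,0}$ is the Chern derivative and $\vartheta z\in H^{0,-1}$. In a local coordinate, Griffiths' curvature formula \cite{Gr} reads $\partial\bar\partial\|z\|^2=\|D'z\|^2+\|\vartheta z\|^2$. Hence
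\begin{equation}\label{grif}
\partial\bar\partial f=\frac{\|(D'z)^\perp\|^2+\|\vartheta z\|^2}{\|z\|^2},
\end{equation}
where $\perp$ denotes the component orthogonal to $z$. In other words, $\Delta f\geq0$, and up to a constant factor $(\Delta f)^{1/2}$ is the speed at which the line $\CC z$ moves in the flat bundle of projective spaces $\mathbb P(H_1(A_b,\CC))$.

\subsection{The height as an energy}

A point $P\in A(\bar K)$ defined over an extension of degree $D$ is a section of $A$ over a branched cover $X\to U$ with $D$ sheets. We pull back $dA$, $\Delta$ and $y$ to $X$. If $x$ denotes the Betti coordinates of $P$, then $\|\nabla x\|^2dA$ is a constant multiple of the pull-back of the Betti form. The integral of that form over $X$ is the canonical height relative to the function field of $X$, see \cite[Th.~B]{GV}. Therefore,
\begin{equation}\label{height}
\frac1D\int_X\|\nabla x\|^2\,dA\ll\hh(P).
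\end{equation}

From now on, $P$ is a non-torsion point and $\delta$ is any positive number with
$$\frac1D\int_X\|\nabla x\|^2\,dA\leq\delta^2.$$
When $P$ is replaced by $mP$, we may replace $\delta$ by $m\delta$. \emph{All implied constants are independent of $P$, $X$ and $\delta$.}

To integrate along paths, we fix a closed coordinate disc $V$ in the interior of $\mathcal F$. By a \emph{sweep} we mean a smooth map $p:V\times[0,1]\to U$ such that $p(b,0)=b$ and each $p(\cdot,s)$ is an embedding. For a fixed sweep and any $F\geq0$,\begin{equation}\label{sweep}
\int_V\int_0^1F(p(b,s))\,ds\,dA(b)\ll\int_UF\,dA.
\end{equation}
Almost all paths of a sweep avoid any given finite set, such as the branch locus of $X$. Every element of $\pi_1(U)$ is represented by a sweep with $p(b,1)=b$.

\section{Almost invariant measures}\label{secinv}

For $b\in\mathcal F$, let $\nu_b$ be the probability measure on $\TT$ that gives mass $1/D$ to each of the $D$ values of $P$ above $b$. Let $\nu$ be the average of $\nu_b$ over $V$. Choose representatives $\rho_1=1,\rho_2,\dots,\rho_q$ for $\Sp_n(\ZZ)/\Gamma$, and put
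$$\bar\nu=\frac1q\sum_{j=1}^q\rho_j\nu.$$
We compare measures by the distance $W(\nu,\nu')=\sup\int\phi\,d(\nu-\nu')$, the supremum being over all $1$-Lipschitz functions on $\TT$.

\begin{Lemma}\label{trans}
For each fixed $\gamma\in\Sp_n(\ZZ)$ and all $T\geq2$,
\begin{equation}\label{inv}
W(\gamma\bar\nu,\bar\nu)\ll\delta,
\end{equation}
\begin{equation}\label{cusp}
\int_{y\leq T}y^{1/2}\,W(\nu_b,\nu)\,dA(b)\ll\delta T^{1/2}.
\end{equation}
Moreover, there is a set $S\subset\TT$ with at most $qD$ elements such that $\int\operatorname{dist}(x,S)\,d\bar\nu\ll\delta$.
\end{Lemma}

\begin{proof}
Let $e(b)$ be the mean of $\|\nabla x\|$ over the sheets above $b$. Then $\int_Ue^2\,dA\leq\delta^2$, and hence $\int_Ue\,dA\ll\delta$. Lifting a path to $X$ matches the sheets above its end points. The distance between the corresponding measures, identified by parallel transport, is thus bounded by the integral of $e$ along the path, weighted by the ratio of the Euclidean norm to the Hodge norm.

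Apply this to a sweep representing $\gamma\in\Gamma$. By \eqref{sweep}, $W(\gamma\nu,\nu)\ll\delta$. Since any element of $\Sp_n(\ZZ)$ permutes the cosets $\rho_j\Gamma$, we obtain \eqref{inv}.

Next, join pairs of points of $V$ by straight segments, as in the usual proof of Poincar\'e's inequality. This gives $\int_VW(\nu_b,\nu)\,dA\ll\delta$. We may therefore choose $b\in V$ with $W(\nu_b,\nu)\ll\delta$, and take $S=\bigcup_j\rho_j\operatorname{supp}\nu_b$.

Using finitely many sweeps, we extend the last integral estimate from $V$ to the part of $\mathcal F$ where $y\leq2$. In a cusp, we join $\sigma+iy$ vertically to $\sigma+iy_0$ and average over $1\leq y_0\leq2$. For $y\geq2$, \eqref{comp} and the Cauchy--Schwarz inequality give
$$\int_0^1W(\nu_{\sigma+iy},\nu)\,d\sigma\ll\delta+\int_0^1\!\!\int_1^ys^{1/2}e(\sigma+is)\,\frac{ds}s\,d\sigma\ll\delta y.$$
Integration against $y^{-3/2}dy$ yields \eqref{cusp}.
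\end{proof}

The Fourier coefficients of an exactly invariant measure depend only on the greatest common divisor of the frequency, as was used by Burger \cite{Bu} for $\operatorname{SL}_n(\ZZ)$. We need an approximate version. Let $e_1$ be the first basis vector, and write
$$c(\xi)=\int e^{2\pi i\xi\cdot x}\,d\bar\nu,\qquad a_l=c(le_1),\qquad\alpha(P)=\frac1{\zeta(n)}\sum_{l=1}^\infty\frac{a_l}{l^n}.$$
Fix a smooth, radially decreasing function $\phi\geq0$ on $\RR^n$, supported in $|x|<1$ and equal to $1$ for $|x|\leq1/2$. For $0<r\leq1/2$, we view $\phi_r(x)=\phi(x/r)$ as a function on $\TT$. The next result says that, near the origin, $\bar\nu$ resembles an atom of mass $\alpha(P)$.

\begin{Lemma}\label{atom}
For $0<r\leq1/2$,
$$\int\phi_r\,d\bar\nu=\alpha(P)+O\big(r^{5/2}+\delta r^{-3/2}\big).$$
\end{Lemma}

\begin{proof}
By \eqref{inv}, $|c(\gamma\xi)-c(\xi)|\ll\delta|\xi|$ for $\gamma$ in any fixed finite subset of $\Sp_n(\ZZ)$. We use such moves to bring $\xi\neq0$ to $\gcd(\xi)e_1$, without ever increasing its largest coordinate in absolute value.

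First run the subtractive Euclidean algorithm in each of the $g$ symplectic coordinate planes. This leads to a vector $(d_1,\dots,d_g,0,\dots,0)$, where $d_k$ is the greatest common divisor of the $k$th pair. Then use elementary matrices in $\operatorname{GL}_g(\ZZ)\subset\Sp_n(\ZZ)$, which takes $O(d_1+\dots+d_g)$ further steps. On pairs of integers of size at most $R\geq2$, the subtractive algorithm takes $O(\log^2R)$ steps on average \cite{YK}, and the greatest common divisor has average $O(\log R)$. Consequently,
$$\sum_{0<|\xi|\leq R}|c(\xi)-a_{\gcd(\xi)}|\ll\delta R^{n+1}\log^2R\ll\delta R^{n+3/2}.$$

We insert this in $\int\phi_r\,d\bar\nu=\sum_\xi r^n\hat\phi(r\xi)c(\xi)$. Since $\hat\phi$ decreases rapidly, M\"obius inversion gives
$$\int\phi_r\,d\bar\nu=\sum_{l,d\geq1}\frac{a_l\,\mu(d)}{(ld)^n}\,\Phi(rld)+O\big(r^n+\delta r^{-3/2}\big),\qquad\Phi(s)=\sum_{\xi\neq0}s^n\hat\phi(s\xi).$$
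The function $\Phi$ is bounded, and Poisson summation shows that $\Phi(s)=1-s^n\hat\phi(0)$ for $s\leq1$. Replacing $\Phi$ by $1$ turns the sum into $\alpha(P)$. As $|a_l|\leq1$ and $n\geq4$, the error is
$$\ll\sum_{l,d\geq1}\min\big(r^n,(ld)^{-n}\big)\ll r^{n-1}\log(1/r)\ll r^{5/2}.\qedhere$$
\end{proof}

\section{A determinant of theta functions}\label{secdet}

Everything so far would also hold for $P=0$, where $\alpha(P)=1$. We will now show that $\alpha(P)$ is small when $P$ is a non-torsion point of small height.

\subsection{The determinant}

Let $N$ be a positive even integer. The theta functions of order $N$ are
$$\theta_j(z)=\sum_{k\in\ZZ^g+j/N}e^{\pi iNk^t\tau k+2\pi iNk^tz},\qquad j\in(\ZZ/N\ZZ)^g.$$
Summing over unordered pairs of indices, we define
\begin{equation}\label{gdef}
G(z)=\det(2Y/N)\,e^{-2\pi Nv^tYv}\sum_{\{j,k\}}\left|\det\begin{pmatrix}\theta_j(z)&\theta_k(z)\\\theta_j(0)&\theta_k(0)\end{pmatrix}\right|^2.
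\end{equation}
We write $\Lambda=\ZZ^g+\tau\ZZ^g$.

\begin{Lemma}\label{theta}
The function $G$ is well defined on the total space of $A$ over $U$, and $G\ll y^n$. There is a constant $C_0$, depending only on $g$, with the following property. If $N\|\lambda\|^2\geq C_0$ for all non-zero $\lambda\in\Lambda$, and $z$ is a shortest element of $z+\Lambda$, then
\begin{equation}\label{gsize}
G(z)\asymp\min(1,N\|z\|^2).
\end{equation}
\end{Lemma}

\begin{proof}
The functions $f_j(z)=e^{\pi Nz^tY^{-1}z/2}\theta_j(z)$ are orthogonal for the measure $e^{-\pi N\|z\|^2}du\,dv$ on the fibre, with squared norm $\det(2NY)^{-1/2}$. The reproducing kernel of their span is the periodization of the Bargmann--Fock kernel $N^ge^{\pi NH(z,w)}$. This gives the classical identity
\begin{align*}
\mathcal K(z,w)&:=\det(2Y/N)^{1/2}\sum_jf_j(z)\overline{f_j(w)}\\
&\phantom{:}=\sum_{\lambda\in\Lambda}e^{\pi N(H(z,w)+H(\lambda,w)-H(z,\lambda)-\|\lambda\|^2/2)}.
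\end{align*}
By the Cauchy--Binet formula,
\begin{equation}\label{gram}
G(z)=e^{-\pi N\|z\|^2}\det\begin{pmatrix}\mathcal K(z,z)&\mathcal K(z,0)\\\mathcal K(0,z)&\mathcal K(0,0)\end{pmatrix}.
\end{equation}
Formula \eqref{gdef} shows that $G$ is $\Lambda$-periodic, and \eqref{gram} shows that it does not depend on the symplectic basis. Moreover,
$$G\leq\Big(\sum_{\lambda\in\Lambda}e^{-\pi N\|\lambda\|^2/2}\Big)^2\ll y^n$$
by \eqref{comp}.

Choose linear coordinates $Z$, $W$ in which $\pi NH(z,w)=Z^t\bar W$. Below, $\varepsilon$ is a quantity that tends to zero as $C_0\to\infty$, uniformly in the lattice by a packing argument.

Suppose first that $|Z|\geq1$. Then $\mathcal K(0,0)$ and $e^{-|Z|^2}\mathcal K(z,z)$ are $1+O(\varepsilon)$, while $e^{-|Z|^2/2}|\mathcal K(z,0)|\leq e^{-1/2}+\varepsilon$. Hence $G\asymp1$.

Suppose next that $|Z|\leq1$. For $|Z|,|W|\leq2$, the difference $\mathcal K-e^{Z^t\bar W}$ is holomorphic in $(Z,\bar W)$ and bounded by $\varepsilon$. In \eqref{gram}, subtract the second row and column from the first. By Cauchy's estimates, the determinant becomes
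$$\big(e^{|Z|^2}-1+O(\varepsilon|Z|^2)\big)\big(1+O(\varepsilon)\big)-O(\varepsilon^2|Z|^2)\asymp|Z|^2.\qedhere$$
\end{proof}

\subsection{Conjugates near the origin}

The following estimate is the main step of the proof.

\begin{Proposition}[A non-concentration estimate]\label{rep}
There is a constant $c>0$ such that
$$\nu\{x;\ |x|\leq c\,\delta^{1/4}\}\ll\delta^{1/2}.$$
\end{Proposition}

\begin{proof}
We may assume that $\delta$ is small. Put $T=\delta^{-1/2}$, and let $N$ be the least even integer exceeding $C_1T$, where $C_1$ is a large constant. By \eqref{comp}, the estimate \eqref{gsize} holds wherever $y\leq2T$.

On the corresponding part of $X$, let $z$ be a shortest representative of $P$ and put $f=\log(N\|z\|^2)$. Where $f\leq0$, this representative is unique and holomorphic. Its zeroes are isolated, since $P\neq0$. Fix a smooth non-decreasing function $\psi$ with $\psi(s)=s$ for $s\leq-1$ and $\psi$ constant for $s\geq0$. We will compare $\Psi=\psi(f)$ with $F=\log G(P)$. By \eqref{gsize}, $F-\Psi=O(1)$ for $y\leq2T$.

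We first estimate the total Laplacian of $\Psi$. The minors in \eqref{gdef} are holomorphic on $X$, so \eqref{schw} and \eqref{grad} give
\begin{equation}\label{qsh}
\Delta F\,dA\geq-\big(g+2\pi N\|\nabla x\|^2\big)\,dA
\end{equation}
as measures on all of $X$. The right-hand side has finite mass, so $I=\int_X\Delta F\,dA$ exists in $(-\infty,\infty]$. Let $m(s)$ be the integral of $F\,d\sigma$ over the curve $y=s$ in $X$. By Green's formula, $m'(s)=\int_{y<s}\Delta F\,dA$ for almost all $s>1$, and this tends to $I$. Since $m(s)\leq O(D\log s)$ for large $s$ by Lemma~\ref{theta}, we must have $I\leq0$.

Let $\chi=\chi_0(y/T)$, where $\chi_0$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $[0,1]$ and supported in $[0,2)$. The region $y\geq T$ in $X$ has area $O(D/T)$. By \eqref{qsh},
$$\int_X\chi\,\Delta F\,dA\leq-\int_X(1-\chi)\,\Delta F\,dA\leq O\big(D/T+DN\delta^2\big).$$
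As $\Delta\chi$ is bounded and supported in $T\leq y\leq2T$, we also have
$$\int_X\chi\,\Delta(\Psi-F)\,dA=\int_X(\Psi-F)\,\Delta\chi\,dA=O(D/T).$$
Thus,
\begin{equation}\label{flux}
\frac1D\int_X\chi\,\Delta\Psi\,dA\leq O(\delta^{1/2}).
\end{equation}

Now write $\Delta\Psi=\psi'(f)\Delta f+\psi''(f)|\nabla f|^2$. The first term is non-negative by \eqref{grif}, as are the point masses at the zeroes of $z$. The second term is supported in the shell $-1\leq f\leq0$, where it is $O(1+N\|\nabla x\|^2)$ by \eqref{grad}.

We claim that the shell has area $O(D\delta^{1/2})$. By \eqref{comp}, its points above $b$ satisfy $r_1\leq|x|\leq r_2/2$, with $r_1\asymp(Ny)^{-1/2}$ and $r_2\asymp(y/N)^{1/2}$. If $C_1$ is large, then $r_2\leq1/2$. The function $\phi_{r_2}-\phi_{r_1}$ is non-negative, equals $1$ at these points and has Lipschitz constant $O(1/r_1)$. When we apply Lemma~\ref{atom} to it, the two terms $\alpha(P)$ cancel. Since $\nu\leq q\bar\nu$, the proportion of sheets above $b$ that lie in the shell is
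$$\ll(y/N)^{5/4}+\delta(Ny)^{3/4}+(Ny)^{1/2}\,W(\nu_b,\nu).$$
By \eqref{cusp}, the integral of this expression over $y\leq2T$ is
$$\ll T^{-1}+\delta T^{3/4}+\delta T\ll\delta^{1/2},$$
which proves the claim. Together with \eqref{flux}, it gives
\begin{equation}\label{upper}
\frac1D\int_{f<-1,\ y\leq T}\Delta f\,dA\ll\delta^{1/2}.
\end{equation}

It remains to see that conjugates close to the origin contribute to \eqref{upper}. Since $\Gamma$ acts irreducibly on $\CC^n$, there are $\gamma_1,\dots,\gamma_k\in\Gamma$ whose inverses span the full matrix algebra. For each $b\in V$, the projective subspaces $\mathbb P(\gamma_jH^{-1,0}_b)$ then have no common point. By compactness, any path that meets all of them has length bounded below, uniformly for $b\in V$.

Fix a sweep whose paths return $k$ times to their starting point, so that parallel transport from the $j$th return back to the start is $\gamma_j$. For small $\delta$, the sweep lies in $y\leq T$. Choose $b\in V$ and a sheet above $b$ uniformly at random, and lift the corresponding path. Let $c_0$ be a small constant. By \eqref{sweep} and Markov's inequality, the probability that the Betti coordinates of $P$ move by more than $c_0N^{-1/2}$ along the path is $O(N^{1/2}\delta)$.

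Outside this event, a lift starting in $|x|\leq c_0N^{-1/2}$ stays in $f<-1$, and almost surely it avoids the zeroes of $z$. The line $\CC z$, transported back to the start, meets each $\mathbb P(\gamma_jH^{-1,0}_b)$. By \eqref{grif} and the Cauchy--Schwarz inequality, $\int_0^1\Delta f\,ds\gg1$ along such a lift. Taking expectations and using \eqref{sweep} and \eqref{upper}, we conclude that
$$\nu\{x;\ |x|\leq c_0N^{-1/2}\}\ll N^{1/2}\delta+\delta^{1/2}\ll\delta^{1/2}.\qedhere$$
\end{proof}

Applying this to all multiples of $P$, we obtain a bound that does not involve $D$.

\begin{Proposition}[An equidistribution estimate]\label{equi}
For all $l\geq1$, we have $|a_l|\ll(l\delta)^{1/2}$.
\end{Proposition}

\begin{proof}
Suppose that $\delta\leq1$, and let $r$ be a small constant times $\delta^{1/4}$. By Proposition~\ref{rep}, $0\leq\int\phi_r\,d\bar\nu\ll\delta^{1/2}$. The error term in Lemma~\ref{atom} is $O(\delta^{5/8})$, so $|\alpha(P)|\ll\delta^{1/2}$. The same bound is trivial for $\delta>1$.

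Replacing $P$ by $mP$ replaces $a_l$ by $a_{ml}$ and $\delta$ by $m\delta$. Hence $|\alpha(mP)|\ll(m\delta)^{1/2}$. The result now follows from the absolutely convergent inversion formula
$$a_l=\zeta(n)\sum_{m=1}^\infty\frac{\mu(m)}{m^n}\,\alpha(lmP).\qedhere$$
\end{proof}

\section{The Lehmer inequality}\label{secleh}

We can now bound the number of conjugates from below.

\begin{Theorem}[A lower bound for the canonical height]\label{main}
Let $K$ be the function field of a complex curve, and let $A/K$ be an abelian variety of dimension $g\geq2$ with large monodromy. Then there exists $c>0$ such that
$$\hh(P)\geq c\,[K(P):K]^{-8/(2g+1)}$$
for every non-torsion point $P\in A(\bar K)$.
\end{Theorem}

\begin{proof}
Take $D=[K(P):K]$. By \eqref{height}, it is enough to prove that
\begin{equation}\label{goal}
|S|\gg\delta^{-(2g+1)/4}
\end{equation}
whenever $\delta$ is small, where $S$ is the set in Lemma~\ref{trans}. Let $\varepsilon$ be a small constant, and put
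$$M=\lfloor\varepsilon\delta^{-1/4}\rfloor,\qquad\eta=\varepsilon/M,\qquad L=\lceil\delta^{-1/2}\rceil.$$

Write the points of $\TT$ as $x=(t,w,s)$. Here $t$ is the first coordinate, $s$ is its symplectic partner, and $w=(w_1,\dots,w_{n-2})$ consists of the remaining coordinates. The symplectic form is $ts'-st'+\omega(w,w')$. The numbers $a_l$ are the Fourier coefficients of the distribution of $t$ under $\bar\nu$.

We record two consequences of Proposition~\ref{equi}. First, majorizing an interval by a Fej\'er kernel gives, for $1\leq j\leq M$,
$$\bar\nu\{|jt|\leq\eta\}\ll\eta+\max_{1\leq l\leq1/\eta}|a_{jl}|\ll\eta+(\delta M/\eta)^{1/2}.$$
The sum over $j$ is $O(\varepsilon)$. Thus, with probability at least $3/4$,
\begin{equation}\label{dio}
|jt|>\eta,\qquad j=1,\dots,M.
\end{equation}
Second, divide $\RR/\ZZ$ into $L$ equal arcs $J$. Applying a Fej\'er kernel to the difference of two independent copies of $t$, we get
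$$\sum_J\bar\nu\{t\in J\}^2\ll\frac1L\Big(1+\sum_{l=1}^L|a_l|^2\Big)\ll\frac{1+\delta L^2}L\ll\frac1L.$$
By the Cauchy--Schwarz inequality, the $t$-coordinates of any set of measure at least $1/2$ therefore meet $\gg L$ arcs.

Next, let $\epsilon_1,\dots,\epsilon_{n-2}$ be the standard basis of $\ZZ^{n-2}$, and consider the integral symplectic maps
$$u_0(t,w,s)=(t,w,s+t),\qquad u_k(t,w,s)=\big(t,w+t\epsilon_k,s+\omega(w,\epsilon_k)\big).$$
Let $\mathcal H$ be the set of the $M^{n-1}$ products
$$h=u_0^{m_0}u_1^{m_1}\dotsm u_{n-2}^{m_{n-2}},\qquad1\leq m_k\leq M.$$
If $x$ satisfies \eqref{dio}, then the points $hx$ are at mutual distance more than $\eta$. Indeed, if $m_k\neq m_k'$ for some $k\geq1$, their $w_k$-coordinates differ by $(m_k-m_k')t$. Otherwise, their $s$-coordinates differ by $(m_0-m_0')t$.

To show that most of these points are close to $S$, we use the metric
$$d(x,x')=L\,|t-t'|+\frac2\eta\,|x-x'|.$$
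Each $h\in\mathcal H$ is a word of length $O(M)$ in the $u_k$. Every initial segment $h'$ of this word fixes $t$ and has entries of size $O(M^2)$. The function $x\mapsto d(h'x,S)$ thus has Lipschitz constant $O(L+M^2/\eta)$. Removing one letter at a time by means of \eqref{inv}, and then using the defining property of $S$, we find that
$$\int d(hx,S)\,d\bar\nu\ll M\delta\,(L+M^2/\eta)\ll\varepsilon\delta^{1/4}+\varepsilon^3.$$
We choose $\varepsilon$ so that these integrals are at most $1/8$. By Markov's inequality, with probability at least $3/4$ we then have $d(hx,S)<1$ for at least half of the elements $h\in\mathcal H$.

Hence there is a set of measure at least $1/2$ on which both this property and \eqref{dio} hold. Each $x$ in that set gives at least $M^{n-1}/2$ distinct points of $S$, all with first coordinate within $1/L$ of $t$. Choose one such $x$ above each of $\gg L$ arcs. A point of $S$ is then counted at most three times, so
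$$|S|\gg LM^{2g-1}\gg\delta^{-1/2-(2g-1)/4}.$$
This is \eqref{goal}.
\end{proof}

\begin{Corollary}[The Lehmer inequality]
If $A/K$ has large monodromy and dimension $g\geq4$, then \eqref{leh} holds with $\kappa=8/9$, and in particular with $\kappa=1$.
\end{Corollary}

The hypothesis is easy to verify for the hyperelliptic families mentioned in the introduction.

\begin{Corollary}[Hyperelliptic Jacobians]
Let $f\in\CC[x]$ be a square-free polynomial of degree $2g\geq4$, and let $A$ be the Jacobian of the curve $y^2=(x-t)f(x)$ over $K=\CC(t)$. Then \eqref{leh} holds with $\kappa=8/(2g+1)$.
\end{Corollary}

\begin{proof}
By A'Campo \cite{AC}, the pure braid group on $2g+1$ strands acts on the homology of a hyperelliptic curve through a subgroup of finite index in $\Sp_{2g}(\ZZ)$. The braids that move only $t$ form a normal subgroup. Its image $\Gamma$ is infinite, since it contains the square of a non-trivial transvection. By Margulis' normal subgroup theorem \cite{Mar}, an infinite normal subgroup of a lattice in $\Sp_{2g}(\RR)$, $g\geq2$, has finite index. Thus Theorem~\ref{main} applies.
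\end{proof}

\begin{Remark}
The conjectured exponent $1/g$ corresponds to $|S|\gg\delta^{-2g}$ in place of \eqref{goal}. Our argument loses in two places. The cut-off near the degenerate fibres produces the square root in Proposition~\ref{equi}, and \eqref{dio} is obtained by excluding one denominator at a time. We have not been able to remove these losses, nor to obtain $\kappa=1$ for $g=2$ and $g=3$.
\end{Remark}

\begin{thebibliography}{CGHX}

\bibitem[AC]{AC} N. A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. 54 (1979), 318--327.

\bibitem[BFLM]{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. 24 (2011), 231--280.

\bibitem[Bu]{Bu} M. Burger, \emph{Kazhdan constants for $\mathrm{SL}(3,\mathbb Z)$}, J. Reine Angew. Math. 413 (1991), 36--67.

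\bibitem[CGHX]{CGHX} S. Cantat, Z. Gao, P. Habegger and J. Xie, \emph{The geometric Bogomolov conjecture}, Duke Math. J. 170 (2021), 247--277.

\bibitem[DH]{DH} S. David and M. Hindry, \emph{Minoration de la hauteur de N\'eron--Tate sur les vari\'et\'es ab\'eliennes de type C.M.}, J. Reine Angew. Math. 529 (2000), 1--74.

\bibitem[GV]{GV} T. Gauthier and G. Vigny, \emph{The geometric dynamical Northcott and Bogomolov properties}, arXiv:1912.07907.

\bibitem[Gr]{Gr} P. A. Griffiths, \emph{Periods of integrals on algebraic manifolds, III}, Publ. Math. IH\'ES 38 (1970), 125--180.

\bibitem[HS]{HS} M. Hindry and J. H. Silverman, \emph{On Lehmer's conjecture for elliptic curves}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Birkh\"auser, 1990, 103--116.

\bibitem[LS]{LS} N. R. Looper and J. H. Silverman, \emph{A Lehmer-type height lower bound for abelian surfaces over function fields}, arXiv:2108.09577.

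\bibitem[LY]{LY} N. Looper and J. W. Yap, \emph{Uniform boundedness of small points on abelian varieties over function fields}, arXiv:2603.23396.

\bibitem[Mar]{Mar} G. A. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem[Ma]{Ma} D. W. Masser, \emph{Small values of the quadratic part of the N\'eron--Tate height on an abelian variety}, Compositio Math. 53 (1984), 153--170.

\bibitem[Si]{Si} J. H. Silverman, \emph{A Lehmer-type lower bound for the canonical height on elliptic curves over function fields}, arXiv:2402.14771.

\bibitem[YK]{YK} A. C. Yao and D. E. Knuth, \emph{Analysis of the subtractive algorithm for greatest common divisors}, Proc. Nat. Acad. Sci. USA 72 (1975), 4720--4722.

\end{thebibliography}

\end{document}
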